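\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sph}{\mathbf S}
\newcommand{\mm}{\mathfrak m}
\newcommand{\Fix}{\operatorname{\mathsf{Fix}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title{Volume-preserving actions of simple Lie groups on manifolds
with arbitrary fundamental group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every finitely presented group, including the trivial group, is shown
to be the fundamental group of a closed manifold with an effective,
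mixing, volume-preserving analytic action of $SL(d,\RR)$, for each
$d\ge2$. This disproves the conjecture of the Zimmer program that
volume-preserving actions of higher rank simple Lie groups force the
fundamental group to be large.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

In the 1980s R. Zimmer began a systematic study of volume-preserving
actions of noncompact simple Lie groups on closed manifolds. The basic
examples are the double coset spaces $\Lambda\backslash H/C$. Here the
acting group $G$ lies in a Lie group $H$, the subgroup $\Lambda$ is a
cocompact lattice, and $C$ is a compact subgroup that commutes with
$G$ and acts freely on $\Lambda\backslash H$. These manifolds inherit
a large fundamental group from the lattice.

A central question of the subject is whether the fundamental group
must always be large. The expected answer is recorded as a conjecture
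in Fisher's survey \cite{Fisher}: if a simple Lie group $G$ of real
rank at least two acts effectively on a closed manifold $M$ and
preserves a volume form, then a subgroup of finite index in $\pi_1(M)$
maps onto an arithmetic lattice in a Lie group that locally contains
$G$. In particular $M$ should not be simply connected.

We show that there is no restriction on the fundamental group, even
for actions that are analytic, locally free and mixing.

\begin{theorem}\label{th:main}
Let $d\ge2$ and let $\Pi$ be a finitely presented group. There is a
closed connected analytic manifold $M$ with $\pi_1(M)\cong\Pi$, and an
effective analytic action of $SL(d,\RR)$ on $M$, such that:
\begin{description}
\item[(a)] the action preserves an analytic volume form,
\item[(b)] every stabilizer is discrete and torsion free,
\item[(c)] the action is mixing.
\end{description}
One can take $\dim M=16d^2+20d+4$, or half of this when $\Pi$ is
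trivial.
\end{theorem}

By restriction, the same manifolds carry such actions of every
noncompact closed subgroup of $SL(d,\RR)$. As $d$ varies this covers
all noncompact linear simple Lie groups and their lattices.

\subsection{Background}

The main evidence for the conjecture is the following result from
\cite{Gromov}, which holds for more general rigid geometric structures
as well.

\begin{theorem}[{\sc Gromov}]\label{th:gromov}
Let a connected noncompact simple Lie group $G$ with finite center act
analytically and nontrivially on a closed connected manifold $M$,
preserving an analytic volume form and an analytic connection. Then
$\pi_1(M)$ has a linear representation whose Zariski closure contains
a group locally isomorphic to $G$.
\end{theorem}

Zimmer \cite{Zimmer} and Lubotzky \& Zimmer \cite{LZ} obtained strong
conclusions about the linear representations of $\pi_1(M)$ from
``engaging'' hypotheses, which concern the lifts of the action to
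covering spaces.

In the other direction, Katok \& Lewis \cite{KL} made nonhomogeneous
actions of lattices by blowing up fixed points on tori. They kept an
invariant volume form by replacing the radial coordinate with a power
of itself. Benveniste \cite{Benveniste} did the same for connected
groups along closed orbits; see also Benveniste \& Fisher \cite{BF}
and Fisher \& Whyte \cite{FW}. These are the closest precedents for
our constructions. Lattices are known to act on simply connected
manifolds of Kummer type (see Cantat \& Zeghib \cite{CZ}), and
Gogolev, Ontaneda \& Rodriguez Hertz \cite{GOR} used the Kummer
surface to find simply connected partially hyperbolic systems. But
inducing an action from a lattice to $G$ produces a manifold whose
fundamental group maps onto the lattice. We know of no earlier
nontrivial volume-preserving action of a connected noncompact simple
Lie group on a closed simply connected manifold.

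The way we close up actions resembles a construction of Hirsch \cite[\S3]{Hirsch}.
He works in polar coordinates and deforms an action through a
one-parameter family of endomorphisms of the acting group, until it
can be glued into any manifold. His endomorphisms contract the group
to a point, which is impossible for a simple group. We apply a family
of endomorphisms instead to the group of scalars in a normal bundle.
This gives a family of ways to close up the action, one of which has
an invariant volume form. In codimension one the resulting coordinate
is that of Katok and Lewis. In codimension two the construction kills
elements of the fundamental group.

The other ingredient is a cocompact lattice generated by involutions
that have fixed points in $H/C$. That such elements die in the
fundamental group of a quotient is a classical principle (Armstrong
\cite{Armstrong}).

\subsection{Terminology}\label{sec:term}

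Manifolds, bundles, maps, forms and actions are real analytic. A
complex vector bundle is a real analytic bundle whose fibres are
complex vector spaces. Submanifolds and bases of bundles may be
disconnected. The unit sphere in $\RR^{p+1}$ is $\Sph^p$, and
$d\sigma$ is its standard volume form. On $\Sph^0=\{\pm1\}$ this means
the function $\sigma\mapsto\sigma$.

Two facts from general position are used repeatedly. Deleting a
properly embedded submanifold of codimension at least three does not
change the fundamental group. If $Y\subset M$ is such a submanifold of
codimension two, then $\pi_1(M\setminus Y)\to\pi_1(M)$ is onto, and
its kernel is normally generated by the meridians of the components
of $Y$.

\paragraph{Actions and linear charts}
$G$ is a connected Lie group. The \emph{generators} of an action are
the vector fields induced by the Lie algebra of $G$. A \emph{volume
action} $(G,N,\mu)$ is an action on a closed manifold $N$ with an
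invariant volume form $\mu$. It is \emph{mixing} if, with the total
volume scaled to one, $\mu(gA\cap A')\to\mu(A)\mu(A')$ for all Borel
sets $A,A'$ as $g$ leaves compact subsets of $G$.

A \emph{$G$-bundle} is a vector bundle $E\to F$ of positive rank on
which $G$ acts by vector bundle automorphisms. For a \emph{complex}
$G$-bundle these are complex linear. We identify $F$ with the zero
section and put $E^\times=E\setminus F$. If $B$ is a manifold, then
$E\times B\to F\times B$ is a $G$-bundle with $G$ acting trivially on
$B$. In $E\oplus\RR^n$ the action on $\RR^n$ is also trivial. A volume
form on $E$ is \emph{homogeneous} if in local linear trivializations
it equals $\beta\wedge dv$, where $\beta$ is a volume form on the base
and $dv$ is the Lebesgue form on the fibre.

A \emph{linear chart} on $E$, for an action on $N$, is an open
embedding $\Phi$ of a neighborhood of $F\subset E$ into $N$ that takes
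generators to generators. Its restriction to $F$ is then equivariant.
We shrink the domain of a chart whenever convenient. Recall that a map
which embeds $F$, and has invertible derivative along $F$, is an open
embedding near $F$.

\section{Constructions of volume actions}\label{sec:construction}

\subsection{Normalizing the volume}

The following is an explicit equivariant form of Moser's lemma
\cite{Moser}.

\begin{lemma}\label{th:normal}
Let $\Phi$ be a linear chart on $E\to F$ for a volume action
$(G,N,\mu)$.
\begin{description}
\item[(i)] $E$ has an invariant homogeneous volume form $\nu$ such
that $\Phi^*\mu=J\nu$ with $J>0$.
\item[(ii)] For every such $\nu$ there is a function $f>0$ near $F$
such that, with $\Psi(v)=f(v)v$, the map $\Phi'=\Phi\circ\Psi^{-1}$ is
a linear chart and $(\Phi')^*\mu=\nu$. If $J(-v)=J(v)$ for all $v$,
then $f(-v)=f(v)$.
\end{description}
\end{lemma}

\begin{proof}
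Let $D$ be the real rank of $E$ and put $\delta_s(v)=sv$. We may
assume that the domain of $\Phi$ meets each fibre in a ball about the
origin. The maps $\delta_s$ commute with $G$. As $s\to0$, the forms
$s^{-D}\delta_s^*\Phi^*\mu$ converge with their derivatives on compact
sets. The limit is the homogeneous form that agrees with $\Phi^*\mu$
along $F$. Its Lie derivative along every generator vanishes, which
proves (i).

For (ii), define $f>0$ by
\[
 f(v)^D=D\int_0^1J(sv)\,s^{D-1}\,ds .
\]
The generators annihilate $J$, hence each $J\circ\delta_s$, hence $f$.
Because $G$ acts linearly on fibres, $\Psi$ therefore commutes with
the local flows of the generators. Let $\mathcal E$ be the radial
vector field of $E$. Integration by parts gives
$\mathcal E(f^D)=DJ-Df^D$. So the Jacobian of $\Psi$ in each fibre is
\[
 f^{D-1}(f+\mathcal Ef)=f^D+\tfrac1D\,\mathcal E(f^D)=J .
\]
Thus $\Psi$ is a diffeomorphism between neighborhoods of $F$, and
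$\Psi^*\nu=J\nu=\Phi^*\mu$. The last assertion is clear from the
formula for $f$.
\end{proof}

\subsection{Surgery}\label{sec:surgery}

For a $G$-bundle $E$, let $S(E)=E^\times/\RR_{>0}$ be its bundle of
rays.

\begin{theorem}\label{th:surgery}
Let $(G,N,\mu)$ be a volume action and let $p\ge0$. Let $E\to F$ be a
$G$-bundle over a closed manifold, with an invariant homogeneous
volume form $\nu$. Suppose $\Phi$ is a linear chart on $E\times\Sph^p$
with $\Phi^*\mu=\nu\wedge d\sigma$. Then the action and the volume form
on
\[
 M^\circ=N\setminus\Phi(F\times\Sph^p)
\]
extend to a volume action on a closed manifold $M=M^\circ\sqcup S(E)$.
Here $S(E)$ is a submanifold of codimension $p+1$ carrying its natural
action, and its meridian spheres are the $\Phi(\{v\}\times\Sph^p)$ for
small $v\ne0$.
\end{theorem}

\begin{proof}
Let $D$ be the rank of $E$. For $t>0$ consider the endomorphism
$\theta_t(\lambda)=\lambda^t$ of $\RR_{>0}$, and set
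\begin{equation}\label{eq:Lreal}
 L=(E^\times\times\RR^{p+1})\big/
 \bigl((\lambda v,u)\sim(v,\theta_t(\lambda)u)\bigr).
\end{equation}
This is a $G$-bundle over $S(E)$, with action $g[v,u]=[gv,u]$. The map
\[
 j\colon E^\times\times\Sph^p\to L^\times,\qquad j(v,\sigma)=[v,\sigma]
\]
is an equivariant diffeomorphism.

In a local trivialization of $E$ write $\nu=\beta\wedge dv$ and
$v=s\omega$, with $s>0$ and $\omega\in\Sph^{D-1}$. Then
$j(v,\sigma)=[\omega,u]$ with $u=s^t\sigma$, and
\[
 dv=s^{D-1}\,ds\wedge d\omega,\qquad
 du=t\,s^{t(p+1)-1}\,ds\wedge d\sigma .
\]
Choose $t=D/(p+1)$. Then $j$ takes $\nu\wedge d\sigma$ to a nonzero
constant multiple of $\beta\wedge d\omega\wedge du$. Hence
$j_*(\nu\wedge d\sigma)$ extends to an analytic volume form on all
of $L$.

Give $E$ a continuous Euclidean norm, and give $L$ the norm
$\|[v,u]\|=|v|^t|u|$. For small $\epsilon$, glue the disc bundle
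$\{\|\cdot\|<\epsilon^t\}$ to $M^\circ$ by $\Phi\circ j^{-1}$. The
result $M$ is an analytic manifold. It is compact and Hausdorff,
because topologically we have removed an open tube from $N$ and
attached a closed disc bundle along the boundary.

The volume forms and generators of the two pieces agree on their
overlap. So the Lie algebra of $G$ acts on $M$ by analytic vector
fields that preserve a volume form. As $M$ is closed, these integrate
to an analytic action of the universal cover of $G$ (Palais
\cite{Palais}). On $M^\circ$ and on $S(E)$ this is the given action,
so it factors through $G$.
\end{proof}

\subsection{Quotients by involutions}

Let $E$ be a complex $G$-bundle of complex rank $k$, and let
$P(E)=E^\times/\CC^*$. We now use the endomorphisms
\[
 \theta_t(\lambda)=\lambda^2|\lambda|^{t-2}\qquad(t>0)
\]
of $\CC^*$. Each is a covering map with kernel $\{\pm1\}$. The member
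of this family that suits the volume is $\theta_k$, and we define
\[
 L(E)=(E^\times\times\CC)\big/
 \bigl((\lambda v,u)\sim(v,\theta_k(\lambda)u)\bigr).
\]
This is a $G$-bundle of real rank two over $P(E)$.

\begin{theorem}\label{th:kummer}
Let $(G,N,\mu)$ be a volume action, and let $\tau$ be an involution of
$N$ that commutes with $G$ and preserves $\mu$. Suppose $\Phi$ is a
linear chart on a complex $G$-bundle $E\to F$ such that
\[
 \Phi(F)=\Fix(\tau),\qquad \tau\Phi(v)=\Phi(-v).
\]
Then the action and the volume form on
$M^\circ=(N\setminus\Fix(\tau))/\tau$ extend to a volume action on a
closed manifold $M=M^\circ\sqcup P(E)$. Moreover:
\begin{description}
\item[(i)] the inclusion of $P(E)$ in $M$ extends to a linear chart on
$L(E)$,
\item[(ii)] for small $v\ne0$, the path $\Phi(e^{is}v)$,
$0\le s\le\pi$, projects to a loop in $M^\circ$ that is contractible
in $M$.
\end{description}
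\end{theorem}

\begin{proof}
Take $\nu$, $J$, $f$ and $\Phi'$ from Lemma \ref{th:normal}. The real
rank of $E$ is even, so $v\mapsto-v$ preserves $\nu$. It also
preserves $\Phi^*\mu$. Therefore $J$ and $f$ are even, and
$\tau\Phi'(v)=\Phi'(-v)$.

The map $v\mapsto[v,1]$ induces an equivariant diffeomorphism
\[
 j\colon E^\times/\{\pm1\}\to L(E)^\times .
\]
In a local trivialization and an affine chart of projective space,
write $v=w\cdot(1,\zeta)$, with $w=se^{i\varphi}$ and
$\zeta\in\CC^{k-1}$. Then $j(v)=[(1,\zeta),u]$ with
$u=s^ke^{2i\varphi}$. The real Lebesgue forms $dv$, $du$, $d\zeta$
satisfy
\[
 dv=s^{2k-1}\,ds\wedge d\varphi\wedge d\zeta
   =\frac1{2k}\,du\wedge d\zeta .
\]
Hence $j_*\nu$ extends to an analytic volume form on $L(E)$.

Give $E$ a continuous Hermitian norm, and give $L(E)$ the norm
$|v|^k|u|$. Glue a small disc bundle of $L(E)$ to $M^\circ$ by
$\Phi'\circ j^{-1}$. The last two paragraphs of the proof of Theorem
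\ref{th:surgery} apply, and give the volume action on $M$ together
with (i). Finally,
\[
 \Phi(e^{is}v)=\Phi'\bigl(f(e^{is}v)e^{is}v\bigr).
\]
The vectors on the right lie in one complex line. So the loop in (ii)
lies in a single fibre of the disc bundle, where it is contractible.
\end{proof}

\section{Lattices generated by reflections}\label{sec:lattice}

Fix $d\ge2$. On the right quaternionic vector space $\HH^{2d+1}$
consider the Hermitian form
\[
 Q(x)=|x_0|^2+\dots+|x_d|^2
      -\sqrt2\,\bigl(|x_{d+1}|^2+\dots+|x_{2d}|^2\bigr).
\]
Its isometry group $H\cong Sp(d+1,d)$ is a connected simple Lie group
with center $\{\pm1\}$, real rank $d$ and dimension $(2d+1)(4d+3)$. It
is simply connected, because its maximal compact subgroup
$Sp(d+1)\times Sp(d)$ is. Put
\[
 C=\{\diag(e^{is},1,\dots,1)\colon s\in\RR\},\qquad
 r=\diag(-1,1,\dots,1).
\]
Thus $C$ is a circle and $r$ is its only element of order two. A
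\emph{reflection} is an element of $H$ conjugate to $r$. The
centralizer of $r$ is
\[
 Z=Sp(1)\times Sp(W),\qquad W=\{x\colon x_0=0\},
\]
where $Sp(W)$ is the isometry group of $Q|W$.

\begin{theorem}\label{th:lattice}
There are cocompact lattices $\Lambda_1\subset\Lambda\subset H$ such
that:
\begin{description}
\item[(i)] $\Lambda$ contains $r$ and is generated by reflections,
\item[(ii)] $\Lambda_1$ is torsion free and has index two in $\Lambda$,
\item[(iii)] if $\rho\in\Lambda$ has finite order, then $1-\rho$ has
rank at most one over $\HH$,
\item[(iv)] $\Lambda_1\cap Z\subset Sp(W)$.
\end{description}
\end{theorem}

The proof uses the normal subgroup theorem \cite[Chapter IV]{Margulis}:

\begin{theorem}[{\sc Margulis}]\label{th:margulis}
Let $\Gamma$ be a lattice in a connected simple Lie group with finite
center and real rank at least two. A normal subgroup of $\Gamma$
either lies in the center of the Lie group or has finite index
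in $\Gamma$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{th:lattice}]
Let $\OO\subset\HH$ be the ring of quaternions whose four coordinates
lie in $\ZZ[\sqrt2]$. Its additive group is free abelian of rank $8$.
Let $\Gamma_{\OO}\subset H$ be the stabilizer of $\OO^{2d+1}$. The
Galois conjugate of $Q$ is positive definite, so $\Gamma_{\OO}$ is a
cocompact lattice in $H$ (Borel \& Harish-Chandra \cite{BHC}, Mostow
\& Tamagawa \cite{MT}).

Let $\Gamma_1$ be the kernel of the action of $\Gamma_{\OO}$ on
$(\OO/3\OO)^{2d+1}$. It is normal of finite index. It is torsion free
by Minkowski's lemma: an integer matrix of finite order that is
congruent to the identity modulo $3$ is the identity. Since
$r\in\Gamma_{\OO}$, the set $\Gamma=\Gamma_1\cup\Gamma_1r$ is a
cocompact lattice.

Let $\Lambda$ be generated by all the reflections in $\Gamma$. It is
normal in $\Gamma$ and contains the noncentral element $r$. By Theorem
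\ref{th:margulis} it has finite index. Setting
$\Lambda_1=\Lambda\cap\Gamma_1$ gives (i) and (ii).

Let $\rho\in\Lambda$ have finite order, with $\rho\ne1$. By (ii),
$\rho^2=1$ and $\rho\equiv r$ modulo $3$. Thus $(1-\rho)/2$ and
$(1-r)/2$ are idempotent endomorphisms of the free $\ZZ_{(3)}$-module
$\OO^{2d+1}\otimes\ZZ_{(3)}$ with the same reduction modulo $3$. They
therefore have the same rank, which is $8$. So $1-\rho$ has rank one
over the division algebra $\OO\otimes\QQ$, and hence over $\HH$. This
proves (iii).

Finally let $\diag(\lambda,A)\in\Lambda_1\cap Z$. Then
$\lambda\in1+3\OO$ and $|\lambda|^2=1$. The elements of norm one in
$\OO$ form a finite group, since their coordinates are bounded under
both embeddings of $\ZZ[\sqrt2]$ in $\RR$. So $\diag(\lambda,1,\dots,1)$
is a torsion element of $\Gamma_1$, and $\lambda=1$.
\end{proof}

\section{Actions on simply connected manifolds}\label{sec:simply}

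From now on $G=SL(d,\RR)$. The form $Q|W$ has signature $(d,d)$, so
$W$ is isometric to $\HH^d\oplus\HH^d$ with the form $a^*b+b^*a$. The
formula
\begin{equation}\label{eq:embed}
 g(a,b)=\bigl(ga,\,(g^{\mathsf T})^{-1}b\bigr)
\end{equation}
embeds $G$ as a closed subgroup of $Sp(W)$. It commutes with $C$, and
$GC\cong G\times C$ is closed in $H$.

\begin{theorem}\label{th:simply}
$G$ has a mixing volume action, with discrete torsion-free
stabilizers, on a closed simply connected manifold $M_0$ of dimension
$8d^2+10d+2$.
\end{theorem}

We first set up the data for Theorem \ref{th:kummer}. The manifold
$X=H/C$ is simply connected, because $H$ is simply connected and $C$
is connected. The torsion-free lattice $\Lambda_1$ acts freely and
properly on $X$, so
\[
 N=\Lambda_1\backslash H/C
\]
is a closed manifold of dimension $8d^2+10d+2$. Let $G$ act on $N$ by
$g\cdot\Lambda_1hC=\Lambda_1hg^{-1}C$. An $H$-invariant volume form on
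$X$ descends to a form $\mu$ on $N$. This form is $G$-invariant,
because $\Ad(g)$ has determinant one on the Lie algebra of $H$ and is
the identity on that of $C$. Left multiplication by any element of
$\Lambda\setminus\Lambda_1$ induces the same involution $\tau$ of $N$.
It commutes with $G$ and preserves $\mu$.

Let $\mathfrak h=\mathfrak z\oplus\mm$ be the decomposition of the Lie
algebra of $H$ into the $+1$ and $-1$ eigenspaces of $\Ad(r)$. Then
$\mathfrak z$ is the Lie algebra of $Z$, and $\dim\mm=8d$. The element
$c_0=\diag(i,1,\dots,1)$ of $C$ satisfies $c_0^2=r$. Hence $\Ad(c_0)$
is a complex structure on $\mm$, and it commutes with $\Ad(G)$ and
$\Ad(C)$. Define
\[
 \widetilde F=\{h\in H\colon hrh^{-1}\in\Lambda\},\qquad
 F=\Lambda_1\backslash\widetilde F/C,\qquad
 E=\Lambda_1\backslash(\widetilde F\times\mm)/C .
\]
In the last quotient $\Lambda_1$ acts on the first factor, and
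$(h,v)c=(hc,\Ad(c^{-1})v)$.

\begin{lemma}\label{th:chart}
$F$ is the fixed point set of $\tau$, and is a closed submanifold of
codimension $8d$. The formulas
\[
 g[h,v]=[hg^{-1},\Ad(g)v],\qquad \Phi[h,v]=\Lambda_1h\exp(v)C
\]
make $E\to F$ a complex $G$-bundle and define a linear chart on it
with $\tau\Phi[h,v]=\Phi[h,-v]$.
\end{lemma}

\begin{proof}
Suppose $\rho\in\Lambda$, $\rho\ne1$, fixes $hC\in X$. Then
$h^{-1}\rho h\in C$, so $\rho$ has finite order. By Theorem
\ref{th:lattice}(ii) its order is two, and so $\rho=hrh^{-1}$.
Conversely, if $h\in\widetilde F$, then $hrh^{-1}$ lies in
$\Lambda\setminus\Lambda_1$ and fixes $hC$. Thus $\Fix(\tau)=F$, and
$\Lambda$ acts freely on the complement of $\widetilde F/C$ in $X$.

The map $hZ\mapsto hrh^{-1}$ from $H/Z$ to $H$ is continuous and
injective, so the preimage of $\Lambda$ is closed and discrete.
Therefore $\widetilde F$ is a properly embedded submanifold of $H$
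whose components are cosets $hZ$. This gives the assertion about
codimension. The group $\Lambda_1\times C$ acts freely and properly on
$\widetilde F$, so $E$ is a complex vector bundle over $F$. The action
of $G$ on $E$ is well defined and complex linear, because $G$ commutes
with $C$.

The identity $hz^{-1}\exp(\Ad(z)v)=h\exp(v)z^{-1}$, applied to
$z\in C$ and to $z\in G$, shows that $\Phi$ is well defined and
equivariant. On the zero section $\Phi$ is the inclusion of $F$. Its
derivative there is invertible, since $\mathfrak h=\mathfrak z\oplus\mm$.
So $\Phi$ is a linear chart near $F$. For $h\in\widetilde F$ and
$\rho=hrh^{-1}$ we have
\begin{equation}\label{eq:rho}
 \rho\,h\exp(v)C=hr\exp(v)C=h\exp(-v)rC=h\exp(-v)C ,
\end{equation}
which proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:simply}]
Theorem \ref{th:kummer} and Lemma \ref{th:chart} give a volume action
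on a closed manifold
\[
 M_0=M^\circ\sqcup P(E),\qquad M^\circ=\Lambda\backslash X^\circ,
 \qquad X^\circ=X\setminus(\widetilde F/C).
\]

\emph{The fundamental group.} The set removed from $X$ has codimension
$8d\ge3$, so $X^\circ$ is connected and simply connected. Thus $M_0$
is connected, and $X^\circ\to M^\circ$ is a universal covering with
deck group $\Lambda$. Since $P(E)$ has codimension two, the
homomorphism
\[
 \Lambda\cong\pi_1(M^\circ)\to\pi_1(M_0)
\]
is onto. Let $\rho=hrh^{-1}$ be any reflection in $\Lambda$, and take
a small nonzero $v\in\mm$. The path
\[
 h\exp(e^{is}v)C,\qquad 0\le s\le\pi,
\]
lies in $X^\circ$. By \eqref{eq:rho} it joins a point to its image
under $\rho$. Its projection to $M^\circ$ therefore represents the
conjugacy class of $\rho$. That loop is contractible in $M_0$ by
Theorem \ref{th:kummer}(ii). The reflections generate $\Lambda$, so
$\pi_1(M_0)$ is trivial.

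\emph{Stabilizers.} The inclusion of $M^\circ$ and the projection
$P(E)\to F$ define an equivariant map $M_0\to\Lambda\backslash H/C$.
So it is enough to examine the stabilizer of a double coset
$\Lambda hC$. This is the projection to $G$ of the discrete group
$h^{-1}\Lambda h\cap GC$, and it is discrete because $C$ is compact.
Suppose it contains an element $g$ of finite order, and choose
$c\in C$ with $gc\in h^{-1}\Lambda h$. The group generated by $gc$ is
discrete and relatively compact, hence finite. By Theorem
\ref{th:lattice}(iii), $1-gc$ has rank at most one. But by
\eqref{eq:embed}, its restriction to $W$ has twice the rank of the
$d\times d$ matrix $1-g$. Therefore $g=1$.

\emph{Mixing.} By Howe \& Moore \cite{HM}, the matrix coefficients of
a unitary representation of $H$ without nonzero invariant vectors tend
to zero at infinity. Hence the closed subgroup $G$ is mixing on
$\Lambda\backslash H$, and so on its factor $\Lambda\backslash H/C$.
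That factor agrees with $M_0$ outside sets of measure zero.
\end{proof}

\section{Prescribing the fundamental group}\label{sec:prescribe}

A finitely presented group is classically realized by surgeries on
$0$-spheres for the generators, followed by surgeries on circles for
the relations. We carry these out in directions on which $G$ acts
trivially. Such directions are found in $M_0\times M_0$, with the
diagonal action and the product volume form, which we now denote
by $\mu$.

\begin{lemma}\label{th:plate}
There are a $G$-bundle $E_1\to Y$ of rank $4$ over a closed connected
manifold, an invariant homogeneous volume form $\nu_1$ on $E_1$, an
open ball $B\subset\RR^4$, and a linear chart $\Phi_1$ on
$E_1\times B$ for the action on $M_0\times M_0$, such that
$\Phi_1^*\mu=\nu_1\wedge dy$.
\end{lemma}

\begin{proof}
Put $\Delta=\Lambda_1\cap Z$. The image of $Z\subset\widetilde F$ is a
component $\Delta\backslash Z/C$ of $F$. By Theorem
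\ref{th:lattice}(iv) this component is
\[
 (\Delta\backslash Sp(W))\times(Sp(1)/C).
\]
The first factor is closed and connected, and the second is a
$2$-sphere. Let $E'$ be the complex $G$-bundle
$(\Delta\backslash Sp(W))\times\mm$, with action
$g(\Delta A,v)=(\Delta Ag^{-1},\Ad(g)v)$. Choose a section $\kappa$ of
$Sp(1)\to Sp(1)/C$ over an open coordinate disc $B_0$. The map
\[
 (\Delta A,v,b)\mapsto[\kappa(b)A,v]
\]
identifies the complex $G$-bundle $E'\times B_0$ with the part of $E$
over an open subset of $F$. By Theorem \ref{th:kummer}(i), the action
on $M_0$ has a linear chart on $L(E')\times B_0$.

Take $E_1=L(E')\times L(E')$ and $Y=P(E')\times P(E')$, and let $B$ be
a ball in $B_0\times B_0$. The product of two copies of the chart is a
linear chart on $E_1\times B$. By Lemma \ref{th:normal}(i) this bundle
has an invariant homogeneous volume form. Contract that form with the
four coordinate fields of $B$, and restrict it to one slice
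$E_1\times\{b\}$. This gives an invariant homogeneous volume form
$\nu_1$ on $E_1$. After changing its sign if necessary, apply Lemma
\ref{th:normal}(ii) to $\nu_1\wedge dy$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\Pi=\langle x_1,\dots,x_m\mid w_1,\dots,w_l\rangle$. The manifold
$M_0\times M_0$ is simply connected, and the action on it is mixing
with discrete torsion-free stabilizers.

\emph{Step 1: generators.} Choose $2m$ distinct points $a_i^\pm\in B$.
For $y\in\RR^4$ put $y^+=y$, and let $y^-$ be the image of $y$ under a
fixed reflection in a hyperplane through the origin. For each $i$,
\[
 (e,y,\pm1)\mapsto\Phi_1(e,\,a_i^\pm+y^\pm)
\]
is a linear chart on $(E_1\oplus\RR^4)\times\Sph^0$. It pulls $\mu$
back to $(\nu_1\wedge dy)\wedge d\sigma$. Apply Theorem
\ref{th:surgery}, with $p=0$ and disjoint tubes, to these $m$ charts.
Call the result $M_1$.

Topologically we have removed $2m$ tubes around submanifolds of
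codimension $8$, which leaves a simply connected manifold. We have
then identified its $2m$ connected boundary components in pairs. By
van Kampen's theorem $\pi_1(M_1)$ is free of rank $m$. A basis is
given by loops $x_1,\dots,x_m$, where $x_i$ crosses the $i$th new
hypersurface once and misses the others.

\emph{Step 2: extending the chart.} Form a $4$-manifold $B'$ from
$B\setminus\{a_1^\pm,\dots,a_m^\pm\}$ by attaching $m$ necks
$\Sph^3\times(-\epsilon,\epsilon)$. The $i$th neck is attached by
\[
 a_i^\pm+y^\pm\longmapsto\bigl(y/|y|,\,\pm|y|^8\bigr).
\]
The reflection in the definition of $y^-$ makes $B'$ orientable. We
claim that the action on $M_1$ has a linear chart on $E_1\times B'$.

Over $B\setminus\{a_1^\pm,\dots,a_m^\pm\}$ we have the chart $\Phi_1$.
Over a neck, in the notation of \eqref{eq:Lreal}, we have the linear
chart
\[
 (e',\omega,u)\mapsto[(e',\omega),u],\qquad
 e'\in E_1,\quad\omega\in\Sph^3,\quad|u|<\epsilon .
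\]
The exponent used in Step 1 was $t=8$, so
\[
 [(e,y),\pm1]=\bigl[(e/|y|,\,y/|y|),\,\pm|y|^8\bigr].
\]
Hence the two charts agree on the zero section, and their fibre
coordinates are related by $e'=e/|y|$. Together they give a linear
chart on $E_1\otimes\ell\to Y\times B'$. Here $\ell$ is the real line
bundle over $B'$ with the positive transition functions $1/|y|$. By
analytic approximation (Grauert \cite{Grauert}), $\ell$ has a nowhere
vanishing analytic section. This proves the claim.

Fix $q\in Y$. The group $\pi_1(B')$ is freely generated by loops that
pass once through one neck. By Step 1, the inclusion of
$\{q\}\times B'$ in $M_1$ is therefore an isomorphism on fundamental
groups.

\emph{Step 3: relations.} Choose disjoint analytically embedded
circles $\gamma_1,\dots,\gamma_l$ in $B'$ that represent the conjugacy
classes of $w_1,\dots,w_l$. Their normal bundles are trivial because
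$B'$ is orientable. Analytic normal frames and the exponential map of
an analytic metric identify a neighborhood of each $\gamma_j$ with a
neighborhood of $\{0\}\times\Sph^1$ in $\RR^3\times\Sph^1$. Step 2
then gives $l$ linear charts on $(E_1\oplus\RR^3)\times\Sph^1$ with
disjoint images. By Lemma \ref{th:normal}(ii) we may assume that each
pulls the volume form back to $\pm(\nu_1\wedge dy)\wedge d\sigma$,
where now $y\in\RR^3$. Apply Theorem \ref{th:surgery} with $p=1$ to
each chart, and call the result $M$.

The deleted submanifolds $Y\times\gamma_j$ have codimension $7$, so
their removal does not change $\pi_1(M_1)$. Each is replaced by a
connected submanifold $S(E_1\oplus\RR^3)$ of codimension two. Its
meridian is freely homotopic in $M_1$ to $\{q\}\times\gamma_j$.
Therefore
\[
 \pi_1(M)\cong\langle x_1,\dots,x_m\mid w_1,\dots,w_l\rangle=\Pi .
\]

\emph{Step 4: properties of the action.} Property (a) is part of
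Theorem \ref{th:surgery}. Each submanifold added in Steps 1 and 3 maps
equivariantly to $Y$, and $Y$ embeds equivariantly in $M_0\times M_0$.
So every stabilizer in $M$ is contained in a stabilizer in
$M_0\times M_0$, which proves (b). The kernel of the action is a
discrete normal subgroup of $G$, hence central and finite. By (b) it
is trivial. The surgeries alter only invariant sets of measure zero,
which proves (c). Finally $\dim M=2\dim M_0$, and for trivial $\Pi$ we
can use $M_0$ itself.
\end{proof}

\section{Lie algebra actions and foliations}\label{sec:applications}

\begin{corollary}\label{th:algebra}
Every finite-dimensional real Lie algebra has an analytic action on
some closed simply connected manifold, preserving a volume form, in
which no nonzero element of the algebra vanishes at any point.
\end{corollary}

\begin{proof}
By Ado's theorem the algebra embeds in $\mathfrak{sl}(d,\RR)$ for some
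$d\ge2$. Restrict the action of Theorem \ref{th:simply}.
\end{proof}

A closed manifold of nonpositive curvature has infinite fundamental
group. The next result shows that this fails for foliated manifolds,
whatever symmetric space the leaves are modeled on.

\begin{corollary}\label{th:foliation}
Let $S$ be a symmetric space of noncompact type. Some closed simply
connected manifold has an analytic foliation, with an invariant
transverse volume form and an analytic leafwise metric, all of whose
leaves are complete and locally isometric to $S$.
\end{corollary}

\begin{proof}
Write $S=K\backslash A$, where $A$ is the identity component of the
isometry group and $K$ is compact and connected. The adjoint
representation embeds $A$ as a closed subgroup of some $SL(d,\RR)$. So
$A$ acts on $M_0$ with discrete torsion-free stabilizers $A_x$. In
particular $K$ acts freely. The closed manifold $K\backslash M_0$ is
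simply connected because $K$ is connected.

The orbits of $A$ project to a foliation with leaves
$K\backslash A/A_x$, which inherit the metric of $S$. Contract the
volume form of $M_0$ with the generators given by a basis of the Lie
algebra of $A$. The resulting form is $A$-invariant, since $A$ is
unimodular, and its kernel is the tangent bundle of the orbits. It
descends to the required transverse volume form.
\end{proof}

\begin{example}
For $d=3$, Theorem \ref{th:simply} gives:
\begin{itemize}
\item \emph{$SL(3,\RR)$ has an effective, locally free, mixing,
volume-preserving analytic action on a closed simply connected
manifold of dimension $104$.}
\end{itemize}
By Theorem \ref{th:gromov} this action preserves no analytic
connection. Outside a submanifold of codimension two it is
nevertheless locally homogeneous, and the fundamental group of that
open set is the arithmetic lattice $\Lambda$. Thus the lattice
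predicted by the conjecture is present on an open dense set, but it is
generated by meridians and dies in the closed manifold.
\end{example}

\end{document}
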